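\documentclass[11pt, a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cHom}{\mathcal{H}om}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

{\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
}
{\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
}

\begin{document}

\title[Pseudorandom specializations of polynomials]{Pseudorandom specializations of polynomials over fields of quadratic size}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study linear specializations that preserve the distribution of the values of a polynomial of degree $d$ in $n$ variables over $\Ff_q$. Pseudorandom generators for such polynomials with seed length almost linear in $d$ were known only for $q$ at least of order $d^4/\epsilon^2$, where $\epsilon$ is the error. We construct one for all $q\geq 4(d+3)^2$, in every characteristic and for every $\epsilon$. For instance, if moreover $q\geq d^{2+\tau}$, with $\tau>0$ and $\epsilon$ fixed, the seed length is $O(d\log d\,\log(nd)+\log q)$. For $q\geq Cd^4/\epsilon^2$, a decomposition by approximate roots gives the optimal seed length $O(d\log n+\log q)$.
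\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $n,d\geq 2$ be integers, $\underline x=(x_1,\ldots,x_n)$ a tuple of indeterminates and $0<\epsilon\leq 1/2$. A random vector $z\in\Ff_q^n$ is said to {\it fool degree $d$ with error $\epsilon$} if every $f\in\Ff_q[\underline x]$ of degree $\leq d$ satisfies
$$\frac12\sum_{a\in\Ff_q}\big|\Pr[f(z)=a]-\Pr[f(y)=a]\big|\leq\epsilon,$$
where $y$ is uniform in $\Ff_q^n$. A {\it generator} for degree $d$ with error $\epsilon$ is a map from a finite set $\Omega$ to $\Ff_q^n$ whose value at a uniform element of $\Omega$ has this property. Its {\it seed length} is $\log|\Omega|$ (logarithms are to base $2$). It is {\it explicit} if it can be evaluated in time polynomial in $n$, $d$, $\log q$ and $\log(1/\epsilon)$.

The general problem is to find explicit generators whose seed length is close to the lower bound $\Omega(d\log(n/d)+\log(q/\epsilon))$ (see \cite{ABK}, \cite{DGV}), over fields as small as possible. Over any finite field, the sums of small-bias vectors introduced by Bogdanov and Viola \cite{BV} give seed length $O(d\log n+d2^d\log(q/\epsilon))$ \cite{Vi}. Over $\Ff_2$, seed length $\widetilde O(d^2\log^2n)$ was recently reached for fixed error \cite{CH}.

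A dependence on $d$ that is linear or almost linear is known only over large fields. The method, initiated by Bogdanov \cite{Bog} and by Derksen and Viola \cite{DV}, is to specialize $f$ to few variables while keeping it indecomposable. Here a non-constant polynomial in several variables is {\it indecomposable} if it cannot be written $u(g)$ with $u$ a one variable polynomial of degree $\geq 2$. The seed length $O(d\log n+\log q)$, which is optimal for $d\leq n^{0.99}$, was obtained in \cite{DV} for $q\gg d^4n^{0.001}/\epsilon^2$, and in \cite{DGV} for $q\gg d2^d/\epsilon+d^4/\epsilon^2$ and large characteristic. The best result so far is that of Cohen and Goldgraber \cite{CG}, who need $q\gg(d\log d)^4/\epsilon^2$, in any characteristic.

We start from the way Bodin, Ch\`eze and D\`ebes \cite{BCD} control specializations. They write $f=u(g)+h$ with $g$ an approximate root of $f$, so that the bad specializations annihilate $h$. They then bound the degree of $h$ and apply the Zippel-Schwartz lemma. A version of this decomposition that is valid in all characteristics removes the logarithms from the result of \cite{CG}.

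\begin{theorem} \label{th:plane}
There is an absolute constant $C$ such that for every prime power $q\geq Cd^4/\epsilon^2$ there is an explicit generator for degree $d$ with error $\epsilon$ and seed length $O(d\log n+\log q)$.
\end{theorem}

Our main concern is what happens below $d^4/\epsilon^2$. All the large field results above use Weil's bound to show that the values of an indecomposable polynomial are uniform up to $O(d^2/\sqrt q)$, and this says nothing when $q<d^4$. The exponent $4$ matters for small fields too: by \cite{CG}, optimal generators for an exponent $<1$ would produce generators over $\Ff_2$. We lower the exponent to $2$, and we remove the dependence of $q$ on $\epsilon$. Throughout, we put $D=d+3$.

\begin{theorem} \label{th:main}
Let $q\geq 4D^2$ and let $\nu$ be a probability measure on $\Ff_q^n$ for which every affine hyperplane has measure $\leq q^{-1/2}$. Let $w\geq 1$ and $N\geq 1040\,wD\log D$ be integers. Choose independently $z_1,\ldots,z_N$ according to $\nu$ and $t_1,\ldots,t_N$ uniformly in $\Ff_q$. Then $t_1z_1+\cdots+t_Nz_N$ fools degree $d$ with error $27Dq\,(D/\sqrt q)^w$.
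\end{theorem}

This is a sum of small-bias vectors as in \cite{BV}, but nothing exponential in $d$ appears. A standard choice of $\nu$, together with theorem \ref{th:plane} for large $q$, gives the following.

\begin{corollary} \label{cor:intro}
For every prime power $q\geq 4D^2$ and every $\epsilon$ there is an explicit generator for degree $d$ with error $\epsilon$ and seed length
$$O\big(\kappa\, d\log(nd)\log(d/\epsilon)+\log q\big),\qquad\text{where }\ \kappa=\frac{\log q}{\log(q/D^2)}.$$
\end{corollary}

We always have $\kappa\leq 1+\log D$, and $\kappa\leq 1+2/\tau$ if $q\geq D^{2+\tau}$. In the latter case, for $\tau$ fixed, $\epsilon\geq d^{-O(1)}$ and $d\leq n^{0.99}$, the seed length is within a factor $O(\log d)$ of the lower bound. We do not know how to remove this last factor (see remark \ref{rem:log}).

The proof of theorem \ref{th:main} has three steps, which resemble those of \cite{BCD}: an exceptional set, a degree estimate and a Zippel-Schwartz lemma. Each needs a different tool. Indecomposability concerns only the number of components of the generic fiber of $f$, and we now have to preserve $w$ cohomology groups for each fiber. The analogue of the zero set of $h$ is a polar variety of the singular support of Beilinson \cite{Be} and Saito \cite{Sa}. Its degree may be far larger than $q$, but so is its codimension compared to $w$, and lemma \ref{lem:ZS} trades one against the other. A purity statement (lemma \ref{lem:purity}) disposes of the components whose codimension is too large for this trade.


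\section{Preliminaries and first results}

In this section $k$ is an algebraically closed field.

\subsection{Decomposition with a prescribed outer polynomial}

The decomposition of \cite{Bo} used in \cite[\S 2]{BCD} extracts an $m$-th root at infinity, and so needs $m$ to be invertible. We invert the outer polynomial at a simple point instead.

\begin{lemma} \label{lem:dec}
Let $f\in k[\underline x]$ have degree $\leq d$, and let $u\in k[t]$ have degree $m\geq 2$, with $u(0)=f(0)$ and $u'(0)\neq 0$. There is a unique pair of polynomials $(g_u,h_u)$ with
\begin{equation*}
f=u(g_u)+h_u \tag{$u$-dec}
\end{equation*}
such that $g_u(0)=0$, $\deg g_u\leq d/m$ and $h_u$ has no term of degree $\leq d/m$. We have $\deg h_u\leq d$, and {\rm ($u$-dec)} commutes with linear homogeneous substitutions of the variables. Moreover $h_u=0$ if and only if $f=u(g)$ for some polynomial $g$ with $g(0)=0$.
\end{lemma}

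\begin{proof}
The series $u(t)-u(0)$ has a compositional inverse $\psi\in t\,k[[t]]$. The conditions say exactly that $g_u$ is the sum of the terms of degree $\leq d/m$ of $\psi(f-f(0))$. This gives existence and uniqueness, and $\deg u(g_u)\leq d$. The other assertions follow from uniqueness.
\end{proof}

\subsection{Specialization to planes}

Analogues of the next statement, with exponentially many polynomials, are proved by Hensel lifting in \cite{DGV} and \cite{CG}. To get a polynomial count we use a theorem of Lucchini, Moscatiello and Spiga \cite{LMS}, which relies on the classification of finite simple groups: {\it there is an absolute constant $\gamma$ such that a subgroup of index $m$ in a finite group lies in at most $\gamma m^{3/2}$ maximal subgroups.}

\begin{proposition} \label{prop:plane}
Let $f\in k[\underline x]$ be indecomposable of degree $\leq d$, and let $v,a\in k^n$ satisfy $\nabla f(v)\cdot a\neq 0$. There are at most $\gamma d^{3/2}$ non-zero polynomials of degree $\leq d$ such that, if none of them vanishes at $b\in k^n$, then $f(v+sa+tb)$ is indecomposable in $k[s,t]$.
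\end{proposition}

\begin{proof}
Translate so that $v=0$ and put $F(s)=f(sa)$. Then $F'(0)\neq 0$. Let $\mathcal U$ be the set of $u\in k[t]$ of degree $\geq 2$ that are not composed of two polynomials of degree $\geq 2$ and satisfy $F=u(G)$ for some $G\in k[s]$ with $G(0)=0$, $G'(0)=1$. Lemma \ref{lem:dec} applies to each $u\in\mathcal U$, and $h_u\neq 0$ because $f$ is indecomposable. We show that these $h_u$ have the required properties.

A subfield of $k(G)$ containing $k(F)$ is generated by a polynomial in $G$, by the polynomial form of L\"uroth's theorem \cite[\S 1.2]{Sc}. Hence $k(G)/k(F)$ has no proper intermediate field. The extension $k(s)/k(F)$ is separable of degree $\leq d$. In the Galois group of its normal closure, $k(G)$ thus corresponds to a maximal subgroup containing the stabilizer of $s$. The field $k(G)$ determines the normalized polynomial $G$, hence $u$. So $|\mathcal U|\leq\gamma d^{3/2}$.

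Suppose that $f(sa+tb)=u(g(s,t))$ with $\deg u\geq 2$, and take $\deg u$ minimal. As $F'(0)\neq 0$, an affine change of $g$ gives $g(0,0)=0$ and $\partial_sg(0,0)=1$. Then $u\in\mathcal U$. By lemma \ref{lem:dec}, $h_u(sa+tb)=0$, and so $h_u(b)=0$.
\end{proof}

\subsection{A Zippel-Schwartz lemma in higher codimension}

The induction below is a probabilistic form of the one by which Ciliberto and Russo \cite{CR} bound the degrees of secant varieties from below. The degree of a closed set of pure dimension is the sum of the degrees of its components.

We recall some classical facts (see \cite[\S 4.3]{Fu}). Let $Z\subsetneq\Pp^n$ be irreducible and let $m_z\leq\deg Z$ be its multiplicity at a point $z$, with $m_z=0$ if $z\notin Z$.
\smallskip

\noindent
{\rm (i)} For $z\in Z$, the tangent cone $C_zZ\subset\Pp^n$ has pure dimension $\dim Z$ and degree $\leq m_z$. It contains every linear subspace of $Z$ through $z$.

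\noindent
{\rm (ii)} The points $z$ for which the join $J(z,Z)$ equals $Z$ form a linear subspace of $Z$, possibly empty, called the vertex. For $z$ off the vertex, $J(z,Z)$ is irreducible of dimension $\dim Z+1$ and degree $\leq\deg Z-m_z$.

\begin{lemma} \label{lem:ZS}
Let $\lambda\geq 1$ and let $\nu$ be a finitely supported probability measure on $\Pp^n(k)$ for which every hyperplane has measure $\leq 2^{-\lambda}$. Let $L_N$ be the span of $N$ independent points with law $\nu$. If $Z\subset\Pp^n$ is closed of pure codimension $e$, then
$$\Pr[L_N\subset Z]^{1/\lambda}\leq 2^e\deg Z\Big/\binom{N+e}{e}.$$
\end{lemma}

\begin{proof}
We use induction on $N+e$, the cases $N=0$ and $e=0$ being trivial. Since $L_N$ is irreducible and $x\mapsto x^{1/\lambda}$ is subadditive, we may take $Z$ irreducible. Denote the left-hand side by $\phi$ and put
$$\alpha=2^{1-e}\binom{N+e-1}{e-1}\phi.$$
For a fixed $z$ off the vertex, the induction hypothesis for $J(z,Z)\supset Z$ gives $\alpha\leq\deg Z-m_z$. So $\alpha\leq\deg Z$, and for all $z$ we have
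$$m_z\leq(\deg Z-\alpha)+\alpha\cdot\mathbf 1_{\rm vertex}(z).$$
The vertex lies in a hyperplane. By Minkowski's inequality, the norm of $z\mapsto m_z$ in $L^\lambda(\nu)$ is therefore at most $\deg Z-\alpha/2$.

Now condition on the first point $z$. If $L_N\subset Z$, then $z\in Z$ and the span of the other $N-1$ points lies in $C_zZ$. The induction hypothesis for $C_zZ$ gives
$$2^{-e}\binom{N+e-1}{e}\phi\leq\|m_z\|_{L^\lambda(\nu)}\leq\deg Z-2^{-e}\binom{N+e-1}{e-1}\phi,$$
and Pascal's rule finishes the proof.
\end{proof}


\section{Proof of theorem \ref{th:plane}} \label{sec:plane}

The generator is that of Bogdanov \cite{Bog}: a random point on a pseudorandom plane. We use three known results.
\smallskip

\noindent
{\rm (a)} A polynomial that is indecomposable over $\Ff_q$ is indecomposable over $\overline\Ff_q$ \cite[theorem 4.2]{BDN}.

\noindent
{\rm (b)} If such a polynomial has degree $\leq d$, its value at a uniform point is within $C_1d^2/\sqrt q$ of uniform in total variation \cite[lemma 12]{DV}.

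\noindent
{\rm (c)} If $q\geq C_2d/\eta$, there is an explicit random vector in $\Ff_q^n$, of seed length $O(d\log n+\log(1/\eta))$, at which each non-zero polynomial of degree $\leq d$ vanishes with probability $\leq\eta$ \cite{GX}.
\smallskip

\noindent
Here $C_1$, $C_2$ are absolute. Statement (c) extends to polynomials over $\overline\Ff_q$, by expanding the coefficients in an $\Ff_q$-basis.

Put $\eta=\epsilon/(4+2\gamma d^{3/2})$. If $C$ is large enough, (c) applies and $C_1d^2/\sqrt q\leq\epsilon/4$. Draw $v,a,b$ independently as in (c), draw $s,t$ uniformly in $\Ff_q$, and output $z=v+sa+tb$. As $1/\eta=O(q)$, the seed length is $O(d\log n+\log q)$.

A non-constant $f$ of degree $\leq d$ is a polynomial in some indecomposable $g\in\Ff_q[\underline x]$, and it suffices to treat $g$. By (a), $g$ is not a $p$-th power over $\overline\Ff_q$, where $p$ is the characteristic. So $\nabla g\neq 0$, and $\nabla g(v)\cdot a=0$ with probability $\leq 2\eta$. By proposition \ref{prop:plane}, the restriction of $g$ to the plane is indecomposable except with probability $(2+\gamma d^{3/2})\eta=\epsilon/2$. By (b), $g(z)$ is within $3\epsilon/4$ of uniform, and the value of $g$ at a uniform point of $\Ff_q^n$ is within $\epsilon/4$ of uniform. \qed


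\section{Proof of theorem \ref{th:main}} \label{sec:main}

Fix a non-constant $f\in\Ff_q[\underline x]$ of degree $\leq d$ and a value $a\in\Ff_q$. We work over $k=\overline\Ff_q$. Let
$$U=\{f\neq a\}\subset\Aa^n\subset\Pp^n$$
and let $j:U\to\Pp^n$ be the inclusion, which is an affine morphism. For a linear subspace $L\subset\Pp^n$, write $j_L:U_L\to L$ for the inclusion of $U_L=U\cap L$. Choose a prime $\ell\nmid q$ and put $\Lambda=\Ff_\ell$. The notation $H^i(U_L)$ refers to $\Qq_\ell$-coefficients.

By Katz \cite{Ka}, the compactly supported Betti numbers of the zero set in $\Aa^e$ of a polynomial of degree $\leq d$ add up to at most $12D^{e+1}$. By excision and Poincar\'e duality,
\begin{equation} \label{eq:katz}
\sum_i\dim H^i(U_L)\leq 13D^{\dim L+1}.
\end{equation}

There are two stages. The first gives a condition on $L$ under which $U_L$ and $U$ have almost the same density of rational points. The second shows that the span of the $z_i$ is very likely to meet this condition.

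\subsection{Stage 1: the exceptional set} \label{ssec:stage1}

\subsubsection{The singular support}

We use the following results on a perverse sheaf $K$ of $\Lambda$-modules on a smooth projective variety $X$ over $k$.
\smallskip

\noindent
{\rm (S1)} There is a closed conical subset $SS(K)\subset T^*X$ of pure dimension $\dim X$ with the following property. Let $\pi$ be a smooth morphism from an open subset of $X$ to a smooth variety. If no non-zero covector of $SS(K)$ is conormal to a fiber of $\pi$, then $\pi$ is locally acyclic relative to $K$ \cite{Be}.

\noindent
{\rm (S2)} There is a cycle $CC(K)$ with positive integer coefficients and support $SS(K)$, whose intersection number with the zero section is $\chi(X,K)$. The coefficient of the zero section is the generic rank of $K$ \cite[5.14, 5.18, 7.13]{Sa}.

\noindent
{\rm (S3)} Let $M\subset X$ be a smooth closed subvariety. Assume that no non-zero covector of $SS(K)$ is conormal to $M$ and that $SS(K)\times_XM$ has pure dimension $\dim M$. Then the characteristic cycle of $K|_M[-\operatorname{codim}M]$ is obtained by restricting $CC(K)$ to $T^*X|_M$ and pushing forward to $T^*M$ \cite[7.6]{Sa}.
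\smallskip

We apply them to $K=j_!\Lambda[n]$ on $\Pp^n$. This sheaf is perverse, since $j_!$ and $Rj_*$ preserve perversity for any affine open immersion $j$ \cite[4.1.3]{BBD}. The projectivized cotangent bundle of $\Pp^n$ is the variety of pairs $(x,\xi)$, where $\xi$ is a hyperplane through the point $x$. Removing the zero section from $CC(K)$ and projectivizing gives an effective cycle $S$ of dimension $n-1$ on this variety. Write $\pr(x,\xi)=x$.

Let $E\subsetneq\Pp^n$ be the span of $r\geq 1$ points, and put
$$S_E=\{(x,\xi)\in\operatorname{Supp}S : E\subset\xi\}.$$
The {\it exceptional set} $\Sigma_E$ is the union of $E$ and of those sets $\pr(T)$, with $T$ an irreducible component of $S_E$, that have codimension at most $2r+1$ in $\Pp^n$.

\begin{proposition} \label{prop:count}
Let $q\geq 4D^2$. Let $L\supset E$ be a linear subspace of dimension $m$, defined over $\Ff_q$ and not contained in the hyperplane at infinity. If $L$ contains a $w$-plane over $k$ that is disjoint from $\Sigma_E$, then
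$$\big|\,q^{-m}|U_L(\Ff_q)|-q^{-n}|U(\Ff_q)|\,\big|\leq 52D\,(D/\sqrt q)^w.$$
\end{proposition}

\subsubsection{Preliminary lemmas}

The first lemma is a well-known form of the weak Lefschetz theorem. For its use in counting points, compare \cite{GL}.

\begin{lemma} \label{lem:lefschetz}
Let $\Pi$ be a $w$-plane in a linear subspace $L$, with $w\geq 0$. If the base change map $(Rj_{L*}\Lambda)|_\Pi\to Rj_{\Pi*}\Lambda$ is an isomorphism, then $H^i(U_L)\to H^i(U_\Pi)$ is bijective for $i<w$ and injective for $i=w$. The hypothesis holds for a general $w$-plane of $L$.
\end{lemma}

\begin{proof}
Let $m=\dim L$; we may assume $m>w$. By hypothesis, the relative group $H^i(U_L,U_\Pi;\Lambda)$ equals $H^i_c(L\setminus\Pi,Rj_{L*}\Lambda)$. The complex $Rj_{L*}\Lambda[m]$ is perverse and $L\setminus\Pi$ is covered by $m-w$ affine open sets. By Artin's theorem \cite[\S 4.1]{BBD} and Mayer-Vietoris, the group vanishes for $i<m-(m-w-1)$, that is, for $i\leq w$. By Nakayama's lemma the same holds with coefficients in $\Zz_\ell$, and so in $\Qq_\ell$.

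The universal $w$-plane of $L$ is smooth over $L$. The last assertion thus follows from smooth base change, and from generic base change \cite[1.9]{De1} over the Grassmannian.
\end{proof}

The second lemma explains why the components of large codimension could be left out of $\Sigma_E$. Its proof uses the criterion of Lu and Zheng \cite{LZ}, tested on the identity morphism only, as in \cite[lecture VI]{Sch}.

\begin{lemma}[purity] \label{lem:purity}
Let $\pi:Y\to B$ be a smooth morphism of relative dimension $\rho$ between smooth varieties, and let $\iota:V\to Y$ be an affine open immersion. Assume that $\pi$ is locally acyclic relative to $\iota_!\Lambda$ outside a closed subset $W\subset Y$ of codimension $\geq 2\rho+2$. Then it is so everywhere, and the formation of $R\iota_*\Lambda$ commutes with base change to any subvariety of $B$.
\end{lemma}

\begin{proof}
Pairs consisting of a separated $B$-scheme of finite type and a complex on it form, with cohomological correspondences, a closed symmetric monoidal $2$-category \cite[\S 2.2]{LZ}. Put $\mathcal F=\iota_!\Lambda$ and $\mathcal X=(Y,\mathcal F)$. Then $\mathcal X$ is dualizable if and only if $\pi$ is locally acyclic relative to $\mathcal F$ \cite[\S 2.3]{LZ}, and base change preserves duals \cite[\S 2.5]{LZ}.

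Let $Y_2=Y\times_BY$, with projections $p_1,p_2$ and diagonal $\Delta$. The canonical morphism $\cHom(\mathcal X,1)\otimes\mathcal X\to\cHom(\mathcal X,\mathcal X)$ is given by the natural map of complexes on $Y_2$
$$\mu:\ A=p_1^*R\cHom(\mathcal F,\pi^!\Lambda)\otimes p_2^*\mathcal F\ \longrightarrow\ A'=R\cHom(p_1^*\mathcal F,p_2^!\mathcal F).$$
The identity of $\mathcal X$ is given by a map $\Delta_*\Lambda\to A'$. To see that $\mathcal X$ is dualizable, it is enough to lift this map to $A$. Indeed a lift is a coevaluation satisfying the first triangle identity, and the second then follows from the universal property of $\cHom(\mathcal X,1)$.

Let $\iota_1,\iota_2$ be the inclusions of $p_1^{-1}(V)$ and $p_2^{-1}(V)$ in $Y_2$. As $\pi$, $p_1$ and $p_2$ are smooth,
$$A=\iota_{2!}\,\iota_2^*\,R\iota_{1*}\Lambda(\rho)[2\rho],\qquad A'=R\iota_{1*}\,\iota_1^*\,\iota_{2!}\Lambda(\rho)[2\rho].$$
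The variety $Y_2$ is smooth, say of dimension $m$, and $\iota_1,\iota_2$ are affine. So $A[m-2\rho]$ and $A'[m-2\rho]$ are perverse. If $Q$ is the cone of $\mu$, then $Q[m-2\rho]$ lies in perverse degrees $-1$ and $0$.

Over $Y\setminus W$ we have dualizability, so $Q$ is supported on $p_1^{-1}(W)\cup p_2^{-1}(W)$. This set has dimension $\leq m-2\rho-2$. A perverse sheaf supported in dimension $\leq\sigma$ lies in ordinary degrees $\geq-\sigma$. Hence $Q[m-2\rho]$ lies in degrees $\geq 2\rho+1-m$, and $Q$ lies in degrees $\geq 1$. Therefore $\operatorname{Hom}(\Delta_*\Lambda,Q)=0$, and the lift exists.

The dual of $\mathcal X$ is $(Y,R\iota_*\Lambda(\rho)[2\rho])$. So if $\iota'$ is a base change of $\iota$, the pull-back $\mathcal G$ of $R\iota_*\Lambda$ is isomorphic to $R\iota'_*\Lambda$. The adjunction map $\mathcal G\to R\iota'_*\iota'^*\mathcal G$ is then an isomorphism, and this is the base change map.
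\end{proof}

\subsubsection{Proof of proposition \ref{prop:count}}

Let $Y=\Pp^n\setminus\Sigma_E$ and let $\pi:Y\to B$ be the linear projection with center $E$. It is smooth of relative dimension $\dim E+1\leq r$. A non-zero covector at $x$ is conormal to the fiber of $\pi$ exactly when its hyperplane contains $E$. By (S1), $\pi$ is locally acyclic relative to $j_!\Lambda$ outside $Y\cap\pr(S_E)$. This set has codimension $\geq 2r+2$ by the definition of $\Sigma_E$, so lemma \ref{lem:purity} applies. Since $L\cap Y$ is the preimage of a linear subspace of $B$, the map $(Rj_*\Lambda)|_L\to Rj_{L*}\Lambda$ is an isomorphism on $L\cap Y$.

By assumption, a general $w$-plane $\Pi$ of $L$ lies in $Y$. It satisfies the hypothesis of lemma \ref{lem:lefschetz} in $L$, and hence also in $\Pp^n$. It follows that the restriction $H^i(U)\to H^i(U_L)$ is bijective for $i<w$. This map commutes with the geometric Frobenius $\mathrm{Fr}$, because $L$ is defined over $\Ff_q$.

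As $U_L$ is smooth and affine, the trace formula and Poincar\'e duality give
$$q^{-m}|U_L(\Ff_q)|=\sum_{i=0}^m(-1)^i\operatorname{tr}\big(\mathrm{Fr}^{-1}\mid H^i(U_L)\big),$$
and likewise for $U$. The terms with $i<w$ agree. The eigenvalues of $\mathrm{Fr}^{-1}$ in degree $i$ have modulus $\leq q^{-i/2}$ \cite[3.3.5]{De2}. Lemma \ref{lem:lefschetz} for a general $i$-plane and \eqref{eq:katz} give $\dim H^i(U_L)\leq 13D^{i+1}$, and the same for $U$. So in each of the two sums, the remaining terms contribute at most
$$\sum_{i\geq w}13D\,(D/\sqrt q)^i\leq 26D\,(D/\sqrt q)^w.$$
This proves the proposition. \qed

\subsection{Stage 2: avoiding the exceptional set} \label{ssec:stage2}

\subsubsection{Degree estimates}

Let $H$ and $\check H$ be the hyperplane classes in the variables $x$ and $\xi$, and put
$$\delta_e=S\cdot H^{n-e}\check H^{e-1}\qquad(1\leq e\leq n).$$
Such polar degrees are governed by the Euler characteristics of general linear sections. This is classical over $\mathbb C$, and it is used for \'etale sheaves in \cite{SFFK}.

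\begin{lemma} \label{lem:deg}
We have $\delta_e\leq 19D^{e+1}$.
\end{lemma}

\begin{proof}
Let $M$ be a general $e$-plane and $\chi_e=\chi_c(U_M)$. For given $(x,\xi)$, the condition $x\in M\subset\xi$ has codimension $n$ in the Grassmannian, or is empty, whereas $\dim S=n-1$. Also $SS(K)\times_{\Pp^n}M$ has pure dimension $e$, since $M$ is a general translate. So (S3) applies. It shows that the cycle $S^M$ attached in the same way to $U_M\subset M$ satisfies $S^M\cdot H^{e-i}\check H^{i-1}=\delta_i$ for $1\leq i\leq e$.

The total Chern class of $T^*M$ is $(1-H)^{e+1}$, and $\mathcal O(1)$ on its projectivization has class $H+\check H$. By (S2) and the formula for the intersection of a cone with the zero section \cite[example 4.1.8]{Fu},
$$(-1)^e\chi_e=(-1)^e(e+1)+\int_{S^M}\frac{(1-H)^{e+1}}{1-H-\check H}.$$
The integrand is $\sum_{i\geq 1}\check H^{i-1}(1-H)^{e+1-i}$, so
$$\chi_e=e+1+\sum_{i=1}^e(-1)^i(e+1-i)\,\delta_i.$$
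With $\chi_0=1$ and $\chi_{-1}=0$ we obtain $(-1)^e\delta_e=\chi_e-2\chi_{e-1}+\chi_{e-2}$. By \eqref{eq:katz} and $D\geq 5$, this gives $\delta_e\leq 13(1+1/D)^2D^{e+1}\leq 19D^{e+1}$.
\end{proof}

We now fix the parameters
$$\beta=q^{-1/2}\leq\frac1{2D},\quad\theta=\lceil 12\log D\rceil,\quad c=\theta w,\quad r=4c,\quad N_0=80cD.$$
Then $28\leq\theta\leq 13\log D$ and $N_0\leq N$. We may assume $n\geq N_0$: otherwise adjoin variables on which $f$ does not depend, and give the $z_i$ independent uniform coordinates there. View the $z_i$ as points of $\Aa^n\subset\Pp^n$. Every hyperplane of $\Pp^n$ over $k$ has measure $\leq\beta$, since its points in $\Ff_q^n$ lie in an affine hyperplane defined over $\Ff_q$.

Let $E$ be the span in $\Pp^n$ of $z_1,\ldots,z_r$. Let $\mathcal Z_e$ be the set of varieties $\pr(T)$ of codimension $e$, with $T$ an irreducible component of $S_E$.

\begin{lemma} \label{lem:polar}
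For every $e$ we have $\sum_{Z\in\mathcal Z_e}\deg Z\leq 19D^{e+1}$. Except with probability $\leq\beta^c$, the sets $\mathcal Z_e$ with $e\leq c$ are all empty.
\end{lemma}

\begin{proof}
Define effective cycles $S_0=S,S_1,\ldots,S_r$, of mixed dimension, as follows. To pass from $S_{i-1}$ to $S_i$, keep each irreducible variety $T$ that lies in the divisor $\{z_i\in\xi\}$, and replace each other $T$ by its intersection cycle with this divisor. The support of $S_r$ is $S_E$.

The set $\mathcal Z_0$ is empty since $\dim S<n$. Fix $1\leq e\leq n$. Give an irreducible $T$ of dimension $n-1-s$ the weight $T\cdot H^{n-e}\check H^{e-1-s}\geq 0$ if $s<e$, and the weight $0$ otherwise. Extend this to cycles by linearity. The divisors above have class $\check H$, so replacing $T$ by its intersection cycle does not increase the weight. Hence $S_r$ has weight $\leq\delta_e$. If $\pr(T)$ has codimension $e$, the weight of $T$ is at least $\deg\pr(T)$, because $\check H$ is ample on the fibers of $\pr$. With lemma \ref{lem:deg}, this proves the first assertion.

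Let $a_{i,s}$ be the expected weight of the part of $S_i$ of dimension $n-1-s$. A given $T$ is kept with probability $\leq\beta$, as one sees by choosing a single point $(x,\xi)\in T$. Thus
$$a_{i,s}\leq\beta a_{i-1,s}+a_{i-1,s-1},\qquad\text{and so}\qquad a_{r,s}\leq\delta_e\binom rs\beta^{r-s}.$$
Summing over $s<e$ and using Markov's inequality, we find that $\mathcal Z_e$ is non-empty with probability $\leq\delta_e2^r\beta^{r-e+1}$. The sum of these bounds over $e\leq c$ is at most
$$38D^{c+1}16^c\beta^{3c+1}\leq 19(4/D)^c\beta^c\leq\beta^c,$$
since $\beta\leq 1/(2D)$, $D\geq 5$ and $c\geq 28$.
\end{proof}

\subsubsection{The span of the $z_i$}

\begin{proposition} \label{prop:avoid}
Except with probability $\leq 2\beta^c$, the span $L_0\subset\Pp^n$ of $z_1,\ldots,z_{N_0}$ contains a $w$-plane disjoint from $\Sigma_E$.
\end{proposition}

\begin{proof}
Fix $z_1,\ldots,z_r$ such that $\mathcal Z_e$ is empty for $e\leq c$. By lemma \ref{lem:polar}, it suffices to bound the conditional probability of failure by $\beta^c$. Let $\mathcal Z$ consist of the members of $\mathcal Z_{c+1},\ldots,\mathcal Z_{2r+1}$ and of one linear subspace of codimension $c+1$ containing $E$. These varieties cover $\Sigma_E$. Their codimensions $e$ satisfy $c<e\leq 9c$, and those of codimension $e$ have total degree $\leq 20D^{e+1}$.

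Denote affine cones in $k^{n+1}$ by hats, and choose vectors $\hat z_i$ above the $z_i$. If $\hat Z\cap\hat L_0$ has codimension $>w$ in $\hat L_0$ for all $Z\in\mathcal Z$, then $\dim L_0\geq w$ and a general $w$-plane of $L_0$ misses $\Sigma_E$. Otherwise, for some $Z\in\mathcal Z$, the preimage of $\hat Z$ under the surjection
$$k^{N_0}\to\hat L_0,\qquad(y_i)\mapsto\sum y_i\hat z_i,$$
has a component of dimension $\geq N_0-w$. Some $N_0-w$ of the coordinates $y_i$ are algebraically independent on this component. Let $I$ be the set of the $w$ other indices. Letting the coordinates in $I$ vary freely, we sweep out a dense subset of $k^{N_0}$. Hence $L_0\subset Z_I$, where $Z_I$ is the iterated join of $Z$ with the points $z_i$, $i\in I$.

Now fix $Z\in\mathcal Z$ of codimension $e$ and a set $I$ of $w$ indices, and condition also on the $z_i$ with $i\in I$. By fact (ii), $Z_I$ is irreducible of degree $\leq\deg Z$ and of codimension $e'$ with $e-w\leq e'\leq e$. There remain $N'\geq N_0-r-w\geq 72cD\geq 8De'$ independent points. Lemma \ref{lem:ZS} with $\lambda=\log(1/\beta)$ gives
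$$\Pr[L_0\subset Z_I]^{1/\lambda}\leq(2e'/N')^{e'}\deg Z\leq(4D)^{w-e}\deg Z.$$
The bound does not depend on the $z_i$ with $i\in I$, so it holds without this last conditioning. There are at most $(3N_0/w)^w=(240\,\theta D)^w$ sets $I$. Summing over $Z$ and $I$, we see that the $1/\lambda$-th power of the probability of failure is at most
$$(240\,\theta D)^w\sum_{e>c}20D^{e+1}(4D)^{w-e}\leq(6720\,\theta D^3)^w\,4^{-c}\leq 2^{-c}.$$
The last step uses $6720\,\theta D^3\leq D^{12}\leq 2^\theta$, which holds for $D\geq 5$. Finally $2^{-c\lambda}=\beta^c$.
\end{proof}

\subsubsection{End of the proof of theorem \ref{th:main}}

Given $z_1,\ldots,z_N$, the vector $z=\sum t_iz_i$ is uniform in the vector subspace of $\Ff_q^n$ that they generate. Let $L\subset\Pp^n$ be the projective closure of this subspace. Then $L\supset L_0\supset E$, and the conditional probability that $f(z)\neq a$ is $q^{-\dim L}|U_L(\Ff_q)|$. By propositions \ref{prop:count} and \ref{prop:avoid}, for $y$ uniform in $\Ff_q^n$,
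$$\big|\Pr[f(z)=a]-\Pr[f(y)=a]\big|\leq 52D\,(D/\sqrt q)^w+2q^{-c/2}\leq 54D\,(D/\sqrt q)^w.$$
It remains to sum over the $q$ values of $a$ and divide by $2$. \qed

\subsection{Explicit version}

\begin{proof}[Proof of corollary \ref{cor:intro}]
By theorem \ref{th:plane} we may assume $q<Cd^4/\epsilon^2$. For $\nu$ we use the powering construction of \cite{AGHP}. Let $s\geq 1$ be minimal with $q^s\geq 2n\sqrt q$. If $s>1$, then $q<4n^2$ and $q^s<16n^4$, so $\Ff_{q^s}$ can be built by exhaustive search. Let $\nu$ be the law of
$$\big(\operatorname{Tr}(b),\operatorname{Tr}(ba),\ldots,\operatorname{Tr}(ba^{n-1})\big),$$
where $a,b$ are independent and uniform in $\Ff_{q^s}$ and $\operatorname{Tr}$ is the trace to $\Ff_q$. Given $a$, a non-zero linear form $\sum c_ix_i$ takes a uniform value at this vector unless $\sum c_ia^{i-1}=0$. So an affine hyperplane has measure $\leq 1/q+n/q^s\leq q^{-1/2}$.

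Apply theorem \ref{th:main} with
$$w=\Big\lceil\frac{2\log(27Dq/\epsilon)}{\log(q/D^2)}\Big\rceil=O\Big(\frac{\kappa\log(d/\epsilon)}{\log q}\Big),\qquad N=\lceil 1040\,wD\log D\rceil.$$
The error is at most $\epsilon$, and each summand $t_iz_i$ has seed length $O(\log(nq))$. As $q\geq d$, we have $\log d\cdot\log(nq)/\log q\leq\log(nd)$. The total seed length is therefore $O(\kappa\,d\log(nd)\log(d/\epsilon))$.
\end{proof}

\begin{remark} \label{rem:log}
The factor $\log D$ in theorem \ref{th:main} arises in proposition \ref{prop:avoid}. Passing from $Z$ to $Z_I$ costs a factor $D^{O(w)}$, which forces us to take $c$ of order $w\log D$. Lemma \ref{lem:ZS} then asks for about $cD$ points. The binomial coefficient in that lemma is natural: if the union of the $N$-secant $(N-1)$-planes of a rational normal curve has codimension $e$, its closure has degree exactly $\binom{N+e}{e}$. We leave open whether the seed length $O(d\log n+\log q)$ can be reached for $q\geq d^{2+\tau}$ and fixed $\epsilon$.
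\end{remark}

\end{document}
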